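\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem,booktabs,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\setlist{itemsep=3pt,topsep=5pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\diag}{\operatorname{diag}}
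\newcommand{\norm}[1]{\lVert #1\rVert}

\title{From Cuts to Quadratic Forms:\\ Tight Bounds for Spectral Sparsification in Turnstile Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lin, Mirrokni, and Woodruff (2026) compute a $(1\pm\eps)$-cut sparsifier
of a weighted graph in a general turnstile stream with $\tO(n/\eps^2)$
bits of space, $\tO(1)$ update time, and $\tO(n/\eps^2)$ recovery time.
For spectral sparsifiers, the best known space bound is
$\tO(n^{6/5}/\eps^4)$, by Chen, Khanna, and Li (FOCS'22). Chen, Chen, and
Yang (2026) showed that linear sketches need dimension $\Omega(n^{6/5})$
at constant $\eps$.

We show that the same three resource bounds suffice for a
$(1\pm\eps)$-cut sparsifier that is also a spectral sparsifier, with
error $\max\{\eps,n^{1/4}\eps^{5/2}\}$, whenever this quantity is below
one. In particular, for $\eps\le n^{-1/6}$ the spectral guarantee costs
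nothing beyond polylogarithmic factors. We also prove a matching lower
bound for all one-pass algorithms, linear or not. For every
$0<\eps\le1/2$, the space complexity of $(1\pm\eps)$-spectral
sparsification in turnstile streams is therefore
$\widetilde\Theta(\min\{n^2,\ n/\eps^2+n^{6/5}/\eps^{4/5}\})$ bits.
\end{abstract}

\section{Introduction}\label{sec:intro}

A sparsifier of a weighted graph $G=(V,E,w)$ on $n$ vertices is a sparse
reweighted subgraph $H$ that can stand in for $G$. Bencz\'ur and
Karger~\cite{BK96} require every cut to keep its weight within a factor
of $1\pm\eps$. Spielman and Teng~\cite{ST11} require the same of the
Laplacian quadratic form $\sum_{uv}w_{uv}(\phi_u-\phi_v)^2$ at every
$\phi\in\R^V$. Such a \emph{spectral} sparsifier preserves not only cuts,
but also effective resistances, Laplacian eigenvalues, and solutions of
Laplacian systems. Offline, the stronger guarantee is free:
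$O(n/\eps^2)$ edges suffice~\cite{BSS12}, and a sparsifier with
$O(n\eps^{-2}\log n)$ edges can be found in near-linear
time~\cite{SS11}.

It is also free in dynamic streams of unweighted graphs. Linear sketches
of size $\tO(n/\eps^2)$ give cut sparsifiers~\cite{AGM12} as well as
spectral sparsifiers~\cite{KLM17}, and the latter can be decoded in
near-linear time~\cite{KMM20}. These sketches accept weighted edges as
long as each edge arrives and leaves with its whole weight.

In a general turnstile stream, an update may add any integer to any edge
weight, and here the two notions separate. Chen, Khanna, and
Li~\cite{CKL22} gave sketches of size $\tO(n/\eps^3)$ for cuts and
$\tO(n^{6/5}/\eps^4)$ for the spectral problem. Lin, Mirrokni, and
Woodruff~\cite{LMW26} then settled the cut problem up to polylogarithmic
factors, with $\tO(n/\eps^2)$ space and recovery time and $\tO(1)$ update
time. For constant $\eps$, their theorem has no spectral analogue, since
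Chen, Chen, and Yang~\cite{CCY26} proved that a linear sketch then needs
dimension $\Omega(n^{6/5})$. At high accuracy, however, the known bounds
are far apart. For $\eps=n^{-1/5}$, the spectral sketch of~\cite{CKL22}
is as large as the graph, while the best lower bound is about $n^{7/5}$.
This raises the following question:
\begin{quote}
\emph{For which $\eps$ can the optimal turnstile cut sparsifier be
upgraded to a spectral sparsifier at no extra cost, and what is the price
of the upgrade for the other values of $\eps$?}
\end{quote}

\subsection{Our results}\label{sec:result}

We answer both parts up to polylogarithmic factors. We use the model
of~\cite{LMW26}, recalled in Section~\ref{sec:prelims}: the stream has
$M$ integer updates of magnitude at most $U$, and the final weights lie
in $\{0,\ldots,U\}$. We write $L_G$ for the Laplacian of $G$.

\begin{theorem}\label{thm:main}
Let $0<\eps<1$ and $M,U,\delta^{-1}\le n^{O(1)}$, and put
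\[
 \eta=\max\{\eps,\ n^{1/4}\eps^{5/2}\}.
\]
There is a one-pass linear sketch with $\tO(n/\eps^2)$ bits of space,
$\tO(1)$ worst-case update time, and $\tO(n/\eps^2)$ worst-case recovery
time whose output $H$ has the following properties with probability at
least $1-\delta$.
\begin{enumerate}
\item $H$ is a positive reweighting of $O(n\eps^{-2}\log n)$ edges of
$G$, and it is a $(1\pm\eps)$-cut sparsifier of $G$.
\item If $\eta<1$, then $(1-\eta)L_G\preceq L_H\preceq(1+\eta)L_G$.
\end{enumerate}
In particular, $H$ is a $(1\pm\eps)$-spectral sparsifier whenever
$\eps\le n^{-1/6}$.
\end{theorem}

Part~1 is the main theorem of~\cite{LMW26}, for which we obtain a new
proof. (Our edge count is smaller by a factor $\log n$, but this comes
only from a final offline step.) Part~2 is the improvement, and it
applies when $\eps<n^{-1/10}$. Running the same algorithm at a higher
accuracy gives a spectral sparsifier for every $\eps$.

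\begin{corollary}\label{cor:spectral}
For every $0<\eps<1$, a one-pass linear sketch computes a
$(1\pm\eps)$-spectral sparsifier with $O(n\eps^{-2}\log n)$ edges, with
probability at least $1-\delta$, using $\tO(1)$ update time and
$\tO(n/\eps^2+n^{6/5}/\eps^{4/5})$ space and recovery time.
\end{corollary}

The second term is necessary. This holds for every streaming algorithm,
and even if only one value of the quadratic form is requested.

\begin{theorem}\label{thm:lower}
There is an absolute constant $C_0$ such that the following holds for
$n^{-1/6}\le\eps\le1/2$. Suppose that a one-pass algorithm reads a stream
with $M,U\le n^{C_0}$, then receives a vector $\phi\in\R^V$, and returns
$\phi^\top L_G\phi$ within a factor of $1\pm\eps$ with probability at
least $3/4$. Then it uses
\[
 \Omega\bigl(n^{6/5}\eps^{-4/5}/\log^2n\bigr)
\]
bits of memory. This remains true if no weight is ever negative during
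the stream and the algorithm has free access to a random string.
\end{theorem}

For $\eps<n^{-1/6}$, the term $n/\eps^2$ dominates, and already cut
sparsifiers need $\Omega(\min\{n^2,n/\eps^2\})$ bits~\cite{ACK16}. Since
the graph itself fits in $\tO(n^2)$ bits, the space complexity of
$(1\pm\eps)$-spectral sparsification for all $0<\eps\le1/2$ is
\[
 \widetilde\Theta\Bigl(\min\Bigl\{n^2,\ \frac n{\eps^2}
                         +\frac{n^{6/5}}{\eps^{4/5}}\Bigr\}\Bigr).
\]
Thus the threshold $n^{-1/6}$ in Theorem~\ref{thm:main} is optimal up to
polylogarithmic factors. So is the error $\eta$, unless the space is
already nearly quadratic. Table~\ref{tab:comparison} compares these
bounds with earlier work. We do not determine the polylogarithmic
factors, and we do not treat spectral approximations of large distortion.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lllll@{}}
\toprule
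Reference & Guarantee & Space & Update & Recovery\\
\midrule
\cite{CKL22} & cut & $\tO(n/\eps^3)$ & --- & $\operatorname{poly}(n)$\\
\cite{LMW26} & cut & $\tO(n/\eps^2)$ & $\tO(1)$ & $\tO(n/\eps^2)$\\
\cite{CKL22} & spectral & $\tO(n^{6/5}/\eps^4)$ & --- & $\operatorname{poly}(n)$\\
This work & spectral, $\eps\le n^{-1/6}$ & $\tO(n/\eps^2)$ & $\tO(1)$ & $\tO(n/\eps^2)$\\
This work & spectral, $\eps\ge n^{-1/6}$ & $\tO(n^{6/5}/\eps^{4/5})$ & $\tO(1)$
  & $\tO(n^{6/5}/\eps^{4/5})$\\
\midrule
\cite{ACK16} & cut, $\eps>n^{-1/2}$ & $\Omega(n/\eps^2)$ bits & & \\
\cite{CCY26} & spectral, $\eps=0.01$ & $\Omega(n^{6/5})$ sketch dimension & & \\
This work & spectral, $\eps\ge n^{-1/6}$ & $\widetilde\Omega(n^{6/5}/\eps^{4/5})$ bits & & \\
\bottomrule
\end{tabular}
\caption{Upper bounds (top) and lower bounds (bottom) for weighted graphs
in general turnstile streams.}
\label{tab:comparison}
\end{table}

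\paragraph{Comparison with the sketching lower bound.}
The bound of~\cite{CCY26} concerns the dimension of real linear sketches
at constant accuracy, and its extension to streaming algorithms is posed
there as an open problem. Theorem~\ref{thm:lower} gives this extension
and adds the tight dependence on $\eps$. In exchange, it loses a factor
$\log^2n$ and uses larger polynomial weights. It also separates two
single-query problems: one cut can be estimated with $\tO(n/\eps)$
bits~\cite{LNSW26}, but one quadratic form cannot when $\eps\ge n^{-1/6}$.

\paragraph{Presentation.}
Sections~\ref{sec:algorithm}--\ref{sec:allcuts} prove
Theorem~\ref{thm:main} from a recovery primitive, which
Section~\ref{sec:cell} implements in near-linear time.
Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and can be read
directly after Section~\ref{sec:prelims}.

\subsection{Technical overview}\label{sec:overview}

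\paragraph{Carrying the estimation error forward.}
A sketch learns the weight of a sampled edge only approximately. Asking
for relative accuracy $\eps$ costs extra factors of $1/\eps$. The insight
of~\cite{LMW26} is that constant accuracy is enough if the estimates are
unbiased, and much of that paper controls the resulting dependent errors.
We do not need unbiased estimates. As in the scheme of
Koutis~\cite{Kou14}, also used in~\cite{CKL22}, we set aside heavy edges
and sample half of what remains. But we set aside only an
\emph{underestimate} of each heavy weight, and by linearity we leave the
difference in the graph. The difference is sampled like any other weight
and is recovered at a later layer. The only error in the output then
comes from fresh sampling coins. It remains to find every edge of
leverage score at least $\alpha\approx\eps^2$ and to estimate its weight
within a factor of two.

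\paragraph{Making a heavy edge visible.}
From sketches at the vertices and a potential $\phi$, we can form a
sketch of the flow $(w_{uv}(\phi_u-\phi_v))_{uv}$. An $\ell_2$
heavy-hitter algorithm therefore finds edges that are heavy in the graph
with \emph{squared} weights. Chen, Khanna, and Li~\cite{CKL22} bridge the
gap by sampling vertices. We color the vertices with $\beta$ colors and
sketch each pair of colors separately, as in the product bucketing
of~\cite{LNSW26}. This takes $\tO(n\beta)$ space, and each update touches
one color pair. We show that an edge of leverage $\alpha$ is likely to
have \emph{constant} leverage in the squared graph of its color pair once
$\beta\gtrsim1/\alpha+(n/\alpha^2)^{1/5}$. The proof flattens the
electrical potential around every sampled vertex and across every
expensive sampled edge. Setting $\alpha\approx\eps^2$ gives both terms of
Corollary~\ref{cor:spectral}.

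\paragraph{Hiding many edges at once.}
The lower bound uses a long path of dense blocks with noisy weights,
which can mask an edge joining its two ends~\cite{CKL22,CCY26}. A single
masked edge of leverage $\eps$ would give only the factor $\eps^{-2/5}$.
We instead join the ends by a star of about $\eps^{-2}$ edges, each of
leverage about $\eps^2$, and ask for their total weight. Chen, Chen, and
Yang~\cite{CCY26} mask one edge by moving its sketch column along the
path. We show that almost all columns of the star can be moved
\emph{together}, at a squared cost that is linear rather than quadratic
in their number. The few remaining edges are masked by their own noise.

\paragraph{From memory to a subspace.}
To handle arbitrary algorithms, we begin the stream with many random
vectors and cancel their sum at the end. The idea of conditioning on the
memory states in such a stream comes from~\cite{HLY19}; see
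also~\cite{JLY26}. We observe that the conditional covariance of the sum
is huge in all but $O(\mathsf S)$ directions, where $\mathsf S$ is the
memory size. A Lindeberg replacement then shows that the algorithm learns
essentially nothing about the input outside these directions.

\subsection{Related work}\label{sec:related}

\paragraph{Graph sketching.}
Our recovery primitive combines known tools: the chain of regularized
Laplacians of~\cite{LMP13,KLM17}, hashing in the resistance
metric~\cite{KMM20}, and precision sampling~\cite{AKO11}. A
polynomial-time procedure for squared graphs appears in~\cite{CKL22}.
Vertex sampling was used earlier for spanners~\cite{FKN21}. Correcting a
subsampled estimate by heavy hitters, layer by layer, is in the spirit of
the recursive sketches of~\cite{BO13}.

\paragraph{Lower bounds.}
The $\Omega(n/\eps^2)$ bound of~\cite{ACK16} was improved by a
logarithmic factor in~\cite{CKST19}. The first superlinear bound for
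weighted spectral sparsification was $n^{21/20-o(1)}$, for sketches whose
measurements each involve the edges at one vertex~\cite{CKL22}. General
reductions from turnstile algorithms to linear sketches appear
in~\cite{LNW14,HLY19,JLY26}, and a transfer from real to integer sketches
appears in~\cite{GLW25}. We prove directly the special case that we need.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Stream model and notation.}
The stream is fixed in advance. It starts from the zero vector on the
$N=\binom n2$ vertex pairs, and each update adds an integer to one
coordinate. The final vector is $w$. Times are measured on a word RAM
with $\Theta(\log n)$-bit words. The notation $\tO$ hides powers of
$\log n$, and \emph{with high probability} means with probability
$1-n^{-c}$ for a constant $c$ of our choice. Both refer to the global
$n$, even when we work on a small subgraph. We assume that $n$ exceeds a
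large constant.

Orient each pair $e=uv$ arbitrarily, and put $b_e=\ind_u-\ind_v$ and
$\nabla_e\phi=b_e^\top\phi$. For a vector $x$ on the pairs, let
$L_x=\sum_ex_eb_eb_e^\top$, and let $x(S,V\setminus S)=\ind_S^\top L_x\ind_S$
be the weight of a cut. Products of vectors are entrywise. For $x\ge0$
and $x_e>0$, the connectivity $\lambda_e(x)$ is the least weight of a cut
separating $u$ from $v$, and $R_e(x)=b_e^\top L_x^+b_e$ is the effective
resistance. We use the standard formula
\begin{equation}\label{eq:dirichlet}
 1/R_e(x)=\min\{\phi^\top L_x\phi:\ \phi\in[0,1]^V,\ \phi_u=0,\ \phi_v=1\}.
\end{equation}
Decreasing $x$ can only decrease $\lambda_e(x)$ and increase $R_e(x)$.

\subsection{Concentration and sparse recovery}

All hash functions in the algorithm are at most $O(\log n)$-wise
independent. They therefore have seeds of $\tO(1)$ bits and can be
evaluated in $\tO(1)$ time. The next lemma shows that this suffices;
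compare~\cite{DMVZ20}.

\begin{lemma}\label{lem:bernstein}
Let $X_i$ be centered random symmetric matrices of dimension
$D\le n^{O(1)}$, with $\norm{X_i}\le a$ and $\norm{\sum_i\E X_i^2}\le v$.
If they are $C\log n$-wise independent for a large constant $C$, then
$\norm{\sum_iX_i}=O(\sqrt{v\log n}+a\log n)$ with high probability.
\end{lemma}
\begin{proof}
Under full independence, integrating the tail in the matrix Bernstein
inequality~\cite{Tro12} gives
$\E\tr(\sum_iX_i)^{2p}\le2D^2\,(C'(\sqrt{vp}+ap))^{2p}$ for an absolute
constant $C'$. The left side depends only on the joint laws of at most
$2p$ summands. Apply Markov's inequality with $p=\Theta(\log n)$.
\end{proof}

We use CountSketch~\cite{CCF04} with bit counters, in the form given
in~\cite{LMW26}.

\begin{lemma}\label{lem:countsketch}
Let $\Gamma$ and $1/\xi$ be at least one and at most polylogarithmic.
There is a random matrix $\Psi$ with $\tO(1)$ rows and $N$ columns, with
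entries in $\{0,\pm1\}$ computable in $\tO(1)$ time from a seed of
$\tO(1)$ bits, that has the following property. Fix $g\in\R^N$ and $t>0$
with $\sum_f\min\{g_f^2/t^2,1\}\le\Gamma$. With high probability, any
vector within $\xi t/3$ of $\Psi g$ in each entry allows us, in $\tO(1)$
time,
\begin{enumerate}
\item to estimate any requested entry $g_e$ within $\pm\xi t$; and
\item to list $\tO(1)$ indices that include all $e$ with $|g_e|\ge\xi t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use $O(\log n)$ independent repetitions. Each hashes the indices into
$C\Gamma\xi^{-2}\log n$ buckets with pairwise independent hashes and
signs. A bucket stores its signed sum. For each bit position of an index,
it also stores the same sum with the sign of every term flipped according
to that bit. At most $\Gamma$ entries of $g$ exceed $t$ in magnitude, and
the others have squared norm at most $\Gamma t^2$. By Chebyshev's
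inequality and a union bound, in each repetition the other entries
contribute at most $\xi t/3$ to every counter in the bucket of $e$, with
probability at least $0.9$. A median gives the estimate. If
$|g_e|\ge\xi t$, then in a good repetition the signs of the counters
reveal the bits of $e$.
\end{proof}

\subsection{Laplacian algorithms and hierarchical decompositions}

\begin{fact}[\cite{ST14,SS11}]\label{fact:solver}
Let $x\ge0$ have $m'$ nonzero entries on $n'\le n$ vertices, and let
these entries and $\gamma$ lie in $[n^{-O(1)},n^{O(1)}]$. Put
$K=L_x+\gamma I$. Each of the following takes $\tO(m'+n')$ time and
succeeds with high probability:
\begin{enumerate}
\item solving a system in $K$ with a polynomially bounded right side, up
to any inverse-polynomial error;
\item computing points $q_v\in\R^D$, with $D=O(\log n)$, such that
$\norm{q_u-q_v}^2=(1\pm0.01)\,b_{uv}^\top K^{-1}b_{uv}$ for all $u,v$;
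\item computing a $(1\pm\eps)$-spectral sparsifier of $x$ with
$O(n'\eps^{-2}\log n)$ edges.
\end{enumerate}
\end{fact}

The next result is used only in the analysis.

\begin{fact}[\cite{Rac02,HHR03}]\label{fact:racke}
For every connected weighted graph $x$ on at most $n$ vertices, there is
a rooted tree with $n^{O(1)}$ nodes and depth $O(\log n)$ whose leaves are
the vertices, with the following property. For a tree edge $t$, let $c_t$
be the weight in $x$ of the cut formed by the leaves below $t$. Then
every indicator $\ind_S$ extends to a $\{0,1\}$-labeling $\chi$ of the
tree with $\sum_tc_t|\nabla_t\chi|\le\tO(1)\cdot x(S,V\setminus S)$.
\end{fact}

\subsection{Leverage scores}

The leverage score of a column $a$ of a matrix $A$ is $a^\top(AA^\top)^+a$.
The scores sum to the rank of $A$, and adding columns does not increase
them. The lower bound uses the next three statements.

\begin{lemma}\label{lem:block}
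Let $A=[A_0\ A_1]$, and let $\tau$ be the total leverage of the columns
of $A_1$. There is a subspace $\mathcal E$ of dimension at most $2\tau$,
equal to $\{0\}$ if $\tau\le1/2$, such that every $\gamma\perp\mathcal E$
satisfies $A_1\gamma=A_0c$ for some $c$ with $\norm c\le\norm\gamma$.
\end{lemma}
\begin{proof}
Split the projection $\Pi=A^+A$ into blocks, so that $\tr\Pi_{11}=\tau$.
Let $\mathcal E$ be spanned by the eigenvectors of $\Pi_{11}$ with
eigenvalue above $1/2$. For $\gamma\perp\mathcal E$, put
$\gamma'=(I-\Pi_{11})^{-1}\gamma$, with the inverse taken on
$\mathcal E^\perp$, and put $c=\Pi_{01}\gamma'$. Applying $A(I-\Pi)=0$ to
$(0,\gamma')$ gives $A_1\gamma=A_0c$. Since
$\Pi_{10}\Pi_{01}=\Pi_{11}-\Pi_{11}^2$, we have
$\norm c^2=\gamma^\top\Pi_{11}(I-\Pi_{11})^{-1}\gamma\le\norm\gamma^2$.
\end{proof}

\begin{fact}[{\cite[Theorem~2]{CLM15}}]\label{fact:reweight}
Let finitely many vectors $z_v$ span a space of dimension at most $r$,
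and let $u>0$. There are weights $\pi_v\in[0,1]$, at most $r/u$ of them
different from one, such that
$\pi_vz_vz_v^\top\preceq u\sum_{v'}\pi_{v'}z_{v'}z_{v'}^\top$ for all $v$.
\end{fact}

\begin{fact}[{\cite[Corollary~2.4]{RV13}}]\label{fact:smallball}
If $X$ is uniform on $\{-1,1\}^N$ and $P$ is an orthogonal projection of
rank $k$, then $\Pp(\norm{PX-y}^2<k/4)\le2e^{-ck}$ for every $y$, where
$c>0$ is absolute.
\end{fact}

\section{The algorithm}\label{sec:algorithm}

\subsection{Parameters and the cell sketch}

We use $J$ layers, each with $T$ rounds. Both are large multiples of
$\log n$, with $J$ chosen first. Put $Z=2^JU\le n^{O(1)}$. Let $\Lambda$
be a sufficiently large power of $\log n$, and set
\[
 \alpha_{\rm c}=\eps^2/\Lambda,\qquad \alpha_{\rm s}=\eta^2/\Lambda.
\]
The number $\beta$ of colors is the least power of two that is at least
$C_\beta\Lambda/\eps^2$, for a large constant $C_\beta$. Since
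$\eta\ge\eps$ and $n/\eta^4\le\eps^{-10}$,
\begin{equation}\label{eq:beta}
 \beta\ge C_\beta\max\bigl\{1/\alpha_{\rm c},\ 1/\alpha_{\rm s},\
                   (n/\alpha_{\rm s}^2)^{1/5}\bigr\}.
\end{equation}
If $\beta>n$, we store $w$ exactly and apply Fact~\ref{fact:solver}(3).
From now on, $\beta\le n$.

\begin{definition}\label{def:visible}
Let $z\ge0$ be a vector on the pairs of a vertex set $V'$. A pair $e$
with $z_e>0$ is \emph{visible} in $z$ if some $\psi\in[0,1]^{V'}$
satisfies $|\nabla_e\psi|\ge1/2$ and
$\sum_fz_f^2(\nabla_f\psi)^2\le2z_e^2$.
\end{definition}

\begin{proposition}[Cell sketch]\label{prop:cell}
For every $V'\subseteq V$, there is a random linear sketch of vectors on
the pairs of $V'$ with a seed of $\tO(1)$ bits, $\tO(1)$ counters per
vertex, polynomially bounded integer coefficients, and $\tO(1)$ update
time. Its decoder runs in $\tO(|V'|)$ time and returns an integer vector
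$p$ with $\tO(|V'|)$ nonzero entries. For each fixed $z$ with entries in
$\{0,\ldots,Z\}$, with high probability $0\le p\le z$, and
$p_e\ge z_e/2$ for every visible $e$.
\end{proposition}

We prove this proposition in Section~\ref{sec:cell}.

\subsection{The tables}

Each layer $k\in\{0,\ldots,J-1\}$ has $O(\log n)$-wise independent
uniform signs $\sigma^k\in\{-1,1\}^N$. Let
$D_k=\prod_{j<k}(1+\sigma^j)$, with $D_0=1$. An entry of $D_k$ equals
$2^k$ with probability $2^{-k}$ and is zero otherwise.

Each round $i\in[T]$ of layer $k$ has a four-wise independent uniform
coloring $V\to[\beta]$. A \emph{cell} consists of all pairs whose
endpoints have a given unordered pair of colors, possibly equal. Its
vertex set is the union of these color classes. The cells partition the
pairs, and each vertex belongs to $\beta$ cells. Let $\Phi_{k,i}$ be the
linear map that applies Proposition~\ref{prop:cell} to every cell. All
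sign families, colorings, and cell sketches use independent seeds.

During the stream, we maintain $\Phi_{k,i}(D_kw)$ for all $k$ and $i$.
The counters are indexed by a vertex and the color of the other endpoint.

\subsection{Recovery: peel and halve}\label{sec:recovery}

The decoder works with implicit vectors $x^0=w,x^1,\ldots,x^J$. At layer
$k$, it does the following.
\begin{enumerate}
\item \emph{Peel.} Start with $p^k=0$. In round $i=1,\ldots,T$, decode
all cells of $\Phi_{k,i}(x^k-p^k)$ and add their outputs to $p^k$.
\item \emph{Halve.} Put $r^k=x^k-p^k$ and $x^{k+1}=(1+\sigma^k)r^k$.
\end{enumerate}
At the end, it forms $\widehat w=\sum_kp^k$ and returns the sparsifier of
$\widehat w$ given by Fact~\ref{fact:solver}(3) at accuracy $\eps/4$.

The required sketches are available by linearity. Indeed,
$x^k=D_kw-o^k$, where $o^0=0$ and $o^{k+1}=(1+\sigma^k)(o^k+p^k)$. The
vector $o^k$ is explicit and is supported on pairs that have already been
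returned. Before round $i$, we subtract $\Phi_{k,i}(o^k+p^k)$ from the
stored counters.

The input of a round depends only on earlier rounds and on the signs of
earlier layers, so it is independent of that round's randomness. By
induction, with high probability every call to
Proposition~\ref{prop:cell} succeeds, and all vectors are integral with
\begin{equation}\label{eq:nonneg}
 0\le p^k\le x^k\le D_kw\le Z.
\end{equation}
In the next two sections, each step is analyzed conditional on the
success of the steps before it.

\section{Local sketch guarantees}\label{sec:local}

\subsection{A heavy edge is visible in its cell}

\begin{lemma}\label{lem:visible}
Fix $x\ge0$ and a pair $e=uv$ with $x_e>0$. If
$x_e\ge\alpha_{\rm c}\lambda_e(x)$ or $x_eR_e(x)\ge\alpha_{\rm s}$, then
with probability at least $0.9$ over the coloring, $e$ is visible in the
restriction of $x$ to its cell.
\end{lemma}
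\begin{proof}
Scale so that $x_e=1$, and condition on the colors of $u$ and $v$. Let
$V_*$ be the set of other vertices that have one of these colors, and put
$q=2/\beta$. A given vertex lies in $V_*$ with probability at most $q$,
and two given vertices do with probability at most $q^2$. All pairs of
the cell lie inside $V_*\cup\{u,v\}$.

\emph{The cut case.} Let $\psi$ indicate one side of a minimum cut
separating $u$ and $v$. The pairs other than $e$ that cross this cut and
lie in the cell have expected total weight at most
$q/\alpha_{\rm c}\le0.1$. If their total weight is at most one, then so
is the sum of their squared weights, and $e$ is visible.

\emph{The spectral case.} Take the minimizer $\phi$
in~\eqref{eq:dirichlet} and write $\Delta_f=|\nabla_f\phi|$, so that
$\sum_fx_f\Delta_f^2\le1/\alpha_{\rm s}$. The \emph{span} of a pair is the
interval between the potentials of its endpoints. Put $\tau=1/(200qn)$,
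and let $F$ be the union of
\begin{enumerate}[label=(\roman*)]
\item the intervals $[0,1/8]$ and $[7/8,1]$;
\item the intervals $[\phi_a-\tau,\phi_a+\tau]$ for $a\in V_*$; and
\item the spans of the pairs $f\subseteq V_*$ with $\Delta_f>\tau$ and
$x_f^2\Delta_f>1$.
\end{enumerate}
Define $\psi_a$ to be the length of $[0,\phi_a]\setminus F$. Then
$|\nabla_f\psi|\le\Delta_f$, and $\nabla_f\psi=0$ if the span of $f$ lies
in $F$. In particular, $\nabla_f\psi=0$ for every $f\subseteq V_*$ with
$\Delta_f\le\tau$.

A pair $f\subseteq V_*$ with $\Delta_f>\tau$ either adds length at most
$\Delta_f$ to $F$, when $x_f^2\Delta_f>1$, or has squared energy
$x_f^2(\nabla_f\psi)^2\le x_f^2\Delta_f^2$, when $x_f^2\Delta_f\le1$. In
both cases its contribution is at most
\[
 \min\{\Delta_f,\ x_f^2\Delta_f^2\}\le x_f\Delta_f^{3/2}
 \le x_f\Delta_f^2/\sqrt\tau.
\]
Hence the expected length of the spans in (iii), and the expected squared
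energy of the pairs inside $V_*$, are each at most
\[
 \frac{q^2}{\alpha_{\rm s}\sqrt\tau}
 =\frac{\sqrt{200n}\,q^{5/2}}{\alpha_{\rm s}}\le0.01,
\]
by~\eqref{eq:beta}. The expected length of the intervals in (ii) is at
most $2\tau qn=0.01$.

It remains to consider the pairs that join $u$ or $v$ to $V_*$. Those
with $\Delta_f\le1/8$ have $\nabla_f\psi=0$ by (i). The others have
expected total weight at most $64q/\alpha_{\rm s}\le0.01$.

We now apply Markov's inequality twice. With probability at least $0.92$,
the intervals in (ii) and (iii) have total length at most $1/4$, and then
$|\nabla_e\psi|\ge1/2$. With probability at least $0.98$, the squared
energy inside $V_*$ and the weight in the previous paragraph add up to at
most one. The pairs other than $e$ then have squared energy at most one,
and $e$ contributes at most one more.
\end{proof}

\subsection{Peeling leaves only light edges}

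\begin{lemma}\label{lem:peel}
With high probability, for every layer $k$ and every pair $e$ with
$r_e^k>0$,
\[
 r_e^k<\alpha_{\rm c}\lambda_e(x^k)\qquad\text{and}\qquad
 r_e^kR_e(x^k)<\alpha_{\rm s}.
\]
\end{lemma}
\begin{proof}
Fix $x=x^k$ and $e$, and let $r$ be the input of some round of layer $k$.
Call $e$ heavy in this round if $r_e>0$ and one of the two inequalities
fails for $r_e$. Since $0\le r\le x$, we have
$\lambda_e(r)\le\lambda_e(x)$ and $R_e(r)\ge R_e(x)$. Thus
Lemma~\ref{lem:visible} applies to $r$. By Proposition~\ref{prop:cell},
the round at least halves the weight of a heavy $e$ with conditional
probability at least $1/2$. Weights only decrease within a layer, so an
edge that is heavy at the end was heavy in every round. It has then been
halved at most $\log_2Z$ times, because its weight is a positive integer.
For large $T=O(\log n)$, a Chernoff bound and a union bound over $k$ and
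$e$ finish the proof.
\end{proof}

\section{Preserving all cuts and quadratic forms}\label{sec:allcuts}

\subsection{The error of one layer}

\begin{lemma}\label{lem:layer}
Write $x=x^k$, $r=r^k$, and $\sigma=\sigma^k$. With high probability,
\begin{equation}\label{eq:layer-cut}
 |(\sigma r)(S,V\setminus S)|\le\frac\eps{8J}\,x(S,V\setminus S)
 \qquad\text{for all }S\subseteq V,
\end{equation}
and, if $\eta<1$,
\begin{equation}\label{eq:layer-spec}
 -\frac\eta{8J}L_x\preceq L_{\sigma r}\preceq\frac\eta{8J}L_x.
\end{equation}
\end{lemma}
\begin{proof}
The vectors $x$ and $r$ are independent of $\sigma$. We fix them, with
$0\le r\le x$ satisfying Lemma~\ref{lem:peel}.

\emph{Quadratic forms.} Put
$X_e=\sigma_er_eL_x^{+/2}b_eb_e^\top L_x^{+/2}$. Then
$\norm{X_e}\le\alpha_{\rm s}$ and $\sum_eX_e^2\preceq\alpha_{\rm s}I$.
Lemma~\ref{lem:bernstein} gives
$\norm{\sum_eX_e}=O(\sqrt{\alpha_{\rm s}\log n})\le\eta/(8J)$ for large
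$\Lambda$. Since $r$ is supported on edges of $x$, this
is~\eqref{eq:layer-spec}.

\emph{Cuts.} It suffices to treat one connected component of $x$. Take
the tree of Fact~\ref{fact:racke}, and let $D=O(\log n)$ bound the number
of edges on its paths. For a pair $e$, let $a_e$ be the vector indexed by
tree edges that equals $\pm c_t^{-1/2}$ on the tree path of $e$, with the
sign given by the direction of traversal, and vanishes elsewhere. Every
tree edge on this path defines a cut that separates the endpoints of $e$.
Hence $\norm{a_e}^2\le D/\lambda_e(x)$. The pairs whose paths use $t$
have total weight $c_t$, so Cauchy--Schwarz gives, for every $g$,
\[
 \sum_ex_e\langle a_e,g\rangle^2
 \le D\sum_ex_e\sum_{t\in\text{path}(e)}\frac{g_t^2}{c_t}=D\norm g^2.
\]
The matrices $X_e=\sigma_er_ea_ea_e^\top/D$ therefore satisfy
$\norm{X_e}\le\alpha_{\rm c}$ and $\sum_eX_e^2\preceq\alpha_{\rm c}I$, and
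with high probability $\norm{\sum_eX_e}=O(\sqrt{\alpha_{\rm c}\log n})$.

Given $S$, take the labeling $\chi$ of Fact~\ref{fact:racke} and put
$g_t=\sqrt{c_t}\,\nabla_t\chi$. Then $\langle a_e,g\rangle^2$ is one if
$e$ crosses $S$ and zero otherwise, and
$\norm g^2\le\tO(1)\cdot x(S,V\setminus S)$. Thus
\[
 |(\sigma r)(S,V\setminus S)|=D\,\Bigl|g^\top\sum_eX_e\,g\Bigr|
 \le\tO(\sqrt{\alpha_{\rm c}})\cdot x(S,V\setminus S).
\]
The hidden factor does not depend on $\Lambda$, so a large $\Lambda$
gives~\eqref{eq:layer-cut}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:spectral}}

\paragraph{Correctness.}
Let $w^k=x^k+\sum_{j<k}p^j$. Then $w^0=w$, $x^k\le w^k$, and
\[
 w^{k+1}=w^k+\sigma^kr^k.
\]
No estimation error appears in this identity. By Lemma~\ref{lem:layer},
each step changes every cut by a factor of $1\pm\eps/(8J)$ and, if
$\eta<1$, every quadratic form by a factor of $1\pm\eta/(8J)$. We have
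$D_J=0$ except with probability $N2^{-J}$, and then $x^J=0$ and
$w^J=\widehat w$. Hence $\widehat w$ approximates $w$ with cut error
$\eps/4$ and, if $\eta<1$, with spectral error $\eta/4$.
By~\eqref{eq:nonneg}, it is nonnegative and supported on edges of $G$.
The final offline step adds error $\eps/4$ and leaves
$O(n\eps^{-2}\log n)$ edges. We have used polynomially many events that
hold with high probability, so the constants can be chosen to make the
total failure probability at most $\delta$.

\paragraph{Space and time.}
In each of the $JT$ rounds, the vertex sets of the cells have total size
$n\beta$, and there are at most $\beta^2\le n\beta$ cells. Each counter
has $O(\log n)$ bits. The space is therefore $\tO(n\beta)=\tO(n/\eps^2)$.
An update changes one cell per round and takes $\tO(1)$ time. The decoder
returns $\tO(n\beta)$ entries in total. Each round subtracts at most this
many entries and decodes its cells in $\tO(n\beta)$ time. We abort any
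run that exceeds these bounds, so they hold in the worst case. This
proves Theorem~\ref{thm:main}.

\paragraph{The corollary.}
Apply Theorem~\ref{thm:main} with
$\eps'=\frac13\min\{\eps,\,n^{-1/10}\eps^{2/5}\}$. The spectral error is
at most $\eps/3$, and $n/\eps'^2=O(n/\eps^2+n^{6/5}/\eps^{4/5})$. Then
apply Fact~\ref{fact:solver}(3) at accuracy $\eps/3$.

\section{Near-linear-time recovery in a cell}\label{sec:cell}

We prove Proposition~\ref{prop:cell}. Let $n'=|V'|$, let $B$ be the
matrix with rows $b_e^\top$ for the pairs of $V'$, and put
\[
 K_\gamma=L_{z^2}+\gamma I.
\]
We run $O(\log n)$ stages with independent randomness. The first has
$\gamma=\gamma_0=nZ^2$, each stage halves $\gamma$, and the last has
$\gamma\le1/n$. A stage begins with an explicit matrix $\widetilde K$,
the sum of a Laplacian with $\tO(n')$ edges and a multiple of $I$, such
that
\begin{equation}\label{eq:invariant}
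 K_\gamma/32\preceq\widetilde K\preceq32K_\gamma.
\end{equation}
In the first stage, $\widetilde K=\gamma_0I$ works.

\paragraph{The sketch of a stage.}
Choose $J'=O(\log n)$ with $4^{J'}\ge128\gamma_0$. Draw $O(\log n)$-wise
independent levels $\nu_e\in\{0,\ldots,J'\}$ with
$\Pp(\nu_e\ge j)=4^{-j}$ for $j\le J'$, and put $y_e=2^{\nu_e}z_e$. Let
$\rho$ be a large multiple of $\log n$, and let $D$ be the dimension in
Fact~\ref{fact:solver}(2). Take $\Psi$ from Lemma~\ref{lem:countsketch},
with $\Gamma$ a large multiple of $\log n$ and $\xi=1/(100D\sqrt\rho)$.
We store $\Psi\diag(y)B$. This matrix is linear in $z$ and has $\tO(1)$
entries per vertex, and an update changes two of its columns.

\paragraph{Point queries.}
Write $R_{uv}=b_{uv}^\top\widetilde K^{-1}b_{uv}$. Compute points $q_v$
with $\widehat R_{uv}:=\norm{q_u-q_v}^2=(1\pm0.01)R_{uv}$, and define the
thresholds
\[
 \theta_e=1/(\rho\widehat R_e).
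\]
These quantities are independent of $\nu$ and $\Psi$, and we fix them.
Since $\widetilde K\preceq64\gamma_0I$, we have $\theta_e\le64\gamma_0$.

For each pair $uv$, let $g^{uv}=\diag(y)B\widetilde K^{-1}b_{uv}$.
By~\eqref{eq:invariant},
$\sum_fz_f^2(b_f^\top\widetilde K^{-1}b_{uv})^2\le32R_{uv}$. Also
$\E4^{\nu_f}\le J'+1$. The sum
$\sum_f\min\{(g^{uv}_f)^2/R_{uv},1\}$ therefore has mean $O(\log n)$, and
by Lemma~\ref{lem:bernstein} it is at most $\Gamma$ with high
probability. Thus Lemma~\ref{lem:countsketch} applies to all $g^{uv}$
simultaneously, with $t=\sqrt{R_{uv}}$. We compute
$\Psi\diag(y)B\widetilde K^{-1}$ by $\tO(1)$ linear solves. Any
$\Psi g^{uv}$ is then a difference of two columns. Since
$R_{uv}\ge n^{-O(1)}$, the error of the solver is within the tolerance of
Lemma~\ref{lem:countsketch}.

We have $g^e_e=y_eR_e$. Dividing the estimate of this entry by
$\widehat R_e$ gives, in $\tO(1)$ time, a number $\widehat y_e$ with
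\begin{equation}\label{eq:point}
 |\widehat y_e-y_e|\le0.02\,y_e+0.02\sqrt{\theta_e}.
\end{equation}

\paragraph{Candidate discovery.}
The distances $\sqrt{\widehat R_e}$ lie in $O(\log n)$ dyadic ranges
$(\varrho/2,\varrho]$. For each such $\varrho$, repeat the following
$O(\log n)$ times. Partition $\R^D$ by a randomly shifted grid of side
$2\sqrt D\varrho$, and choose one vertex $o$ in each occupied cube. For
every other vertex $v$ in that cube, list the large entries of $g^{vo}$
by Lemma~\ref{lem:countsketch}. This yields $\tO(n')$ \emph{candidates}
in $\tO(n')$ time.

With high probability, every $e=uv$ with $y_e^2\ge2\theta_e$ is a
candidate. Indeed, at the scale of $e$, a grid separates $q_u$ and $q_v$
with probability at most $\norm{q_u-q_v}_1/(2\sqrt D\varrho)\le1/2$. When
they share a cube, $\sqrt{R_{uo}}$ and $\sqrt{R_{vo}}$ are at most
$5D\sqrt{R_e}$. Since $g^{uv}=g^{uo}-g^{vo}$, one of these two vectors
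has an entry at $e$ of magnitude at least
\[
 y_eR_e/2\ge0.7\sqrt{R_e/\rho}\ge\xi\cdot5D\sqrt{R_e},
\]
and this entry is listed.

\paragraph{The next approximation.}
Keep a candidate $e$ if $\widehat y_e\ge\sqrt{\theta_e}$, and put
$\widehat z_e=2^{-\nu_e}\widehat y_e$. By~\eqref{eq:point}, every pair
with $y_e^2\ge2\theta_e$ is kept. Conversely, every kept pair has
$y_e\ge0.96\sqrt{\theta_e}$, and hence $\widehat z_e=(1\pm0.05)z_e$. Give
each kept pair the weight $\omega_e=\max\{\widehat z_e^2,\theta_e\}$,
rounded to $O(\log n)$ bits, and give all other pairs weight zero. Then
$\omega^-/2\le\omega\le2\omega^+$, where
\[
 \omega_e^-=\max\{z_e^2,\theta_e\}\,\ind[y_e^2\ge2\theta_e],\qquad
 \omega_e^+=\max\{z_e^2,\theta_e\}\,\ind[y_e^2\ge\theta_e/2].
\]
Each $\omega_e^\pm$ is a function of $\nu_e$ alone. For
$c\in\{1/2,2\}$, the probability that $y_e^2\ge c\theta_e$ lies between
$1/4$ and $1$ times $\min\{1,z_e^2/(c\theta_e)\}$. Therefore
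\[
 z_e^2/8\le\E\omega_e^-\le\E\omega_e^+\le2z_e^2.
\]
The weight $\omega_e^\pm$ is deterministic unless $z_e^2<2\theta_e$, and
in that case
$\omega_e^\pm\,b_e^\top K_\gamma^{-1}b_e\le64\theta_eR_e=O(1/\rho)$.
Apply Lemma~\ref{lem:bernstein} to the matrices
$(\omega_e^\pm-\E\omega_e^\pm)K_\gamma^{-1/2}b_eb_e^\top K_\gamma^{-1/2}$,
with $a,v=O(1/\rho)$. With high probability, $L_{\omega^-}$ and
$L_{\omega^+}$ are within $\pm K_\gamma/16$ of their means. Hence
\[
 K_\gamma/32\preceq L_\omega+\gamma I\preceq6K_\gamma.
\]
Since $K_{\gamma/2}\preceq K_\gamma\preceq2K_{\gamma/2}$, the matrix
$L_\omega+\gamma I$ satisfies~\eqref{eq:invariant} for the next stage.

\paragraph{The output.}
In the last stage, return $p_e=\lceil\widehat z_e/1.05\rceil$ for the
kept pairs and $p_e=0$ for the others. As $z_e$ is an integer, a kept
pair has $z_e/2\le p_e\le z_e$. Suppose that $e$ is visible, with
potential $\psi$. Since $\gamma\le1/n$ and $z_e\ge1$, we have
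$\psi^\top K_\gamma\psi\le3z_e^2$. By Cauchy--Schwarz,
\[
 R_e\ge\frac{(\nabla_e\psi)^2}{\psi^\top\widetilde K\psi}
 \ge\frac1{384z_e^2}.
\]
Thus $\theta_e\le400z_e^2/\rho\le y_e^2/2$, and $e$ is kept. Every stage
takes $\tO(n')$ time, which completes the proof of
Proposition~\ref{prop:cell}.

\section{The lower bound}\label{sec:lower}

In this section, $n^{-1/6}\le\eps\le1/2$. Put $\kappa=10^{-12}$ and
\begin{gather*}
 d=\frac{n^{1/5}\eps^{-4/5}}{\ln^2n},\qquad
 m=\Bigl\lceil\frac1{\eps^2\ln n}\Bigr\rceil,\\
 t=\lceil d/\kappa\rceil,\qquad g=\lceil2\ln n\rceil,\qquad
 h=\lceil400\kappa^{-2}d\ln n\rceil,\qquad s=h+gt.
\end{gather*}
Let $\ell$ be the largest odd integer at most $n/(4s)$. Since
$\eps^{-2}\le n^{1/5}\eps^{-4/5}\le n^{1/3}$, we have $m\le h$,
$s=O(d\log n)=o(n^{0.4})$, and $\ell\ge n/(5s)$. Our goal is to show that
$\Omega(nd)$ bits are necessary.

\subsection{The hard distribution}

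A \emph{layout} is a uniformly random choice of the following disjoint
objects in $V$:
\begin{itemize}
\item an \emph{anchor} $C$ of size $\lfloor n/2\rfloor$, a \emph{root}
$y$, and \emph{terminals} $x_1,\ldots,x_m$;
\item \emph{blocks} $B_1,\ldots,B_\ell$ of size $s$, where $B_j$ consists
of a \emph{helper set} $H_j$ of size $h$ and $g$ \emph{reserves} of size
$t$.
\end{itemize}
Let $B_j^+=B_j$, except that $B_1^+$ also contains the terminals and
$B_\ell^+$ also contains the root. The query vector $\phi$ equals $j$ on
$B_j^+$ and zero on all other vertices.

Put $w_0=n^{44}$ and $w_1=w_0m\ell/s^2$. Each pair gets a mean $\mu_e$
and a standard deviation $\sigma_e$ as follows.
\begin{center}
\begin{tabular}{@{}llll@{}}
\toprule
Type & Pairs & $\mu_e$ & $\sigma_e$\\
\midrule
star & $x_iy$ & $w_0$ & $w_0\eps\sqrt m/10$\\
link & between $B_j$ and $B_{j+1}$ & $w_1$ & $\mu_e/(10\sqrt{\ln n})$\\
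inner & inside $C$ or inside one $B_j^+$ & $n^5w_0$ & $\mu_e/(10\sqrt{\ln n})$\\
other & all remaining pairs & $n^{-5}w_0$ & $\mu_e/(10\sqrt{\ln n})$\\
\bottomrule
\end{tabular}
\end{center}
All $\sigma_e$ lie in $[n^{38},n^{49}]$. Let $F$ be the set of star
pairs, let $\iota$ be a uniform bit, and let $\zeta$ have independent
coordinates $\zeta_e\sim N(0,\sigma_e^2)$. The input is
\[
 w=\bigl\lfloor\mu+\iota\,\theta\ind_F+\zeta\bigr\rfloor,
 \qquad\theta=20\eps w_0.
\]

\begin{lemma}\label{lem:gap}
There is a threshold such that, with probability at least $0.99$, we have
$0\le w\le n^{50}$ and comparing any $(1\pm\eps)$-approximation of
$\phi^\top L_w\phi$ with this threshold reveals $\iota$.
\end{lemma}
\begin{proof}
If $m>1$, then $m\le2/(\eps^2\ln n)$, so $\mu_e/\sigma_e\ge7\sqrt{\ln n}$
for all pairs. If $m=1$, the only exception is the star pair, where the
ratio is at least $20$. This gives the range of $w$.

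Put $E_0=mw_0\ell^2$. Before rounding, $\phi^\top L_w\phi$ is Gaussian.
For $\iota=0$, the star and the links each contribute at most $E_0$ to
its mean $\bar E$, inner pairs contribute nothing, and the other pairs
contribute at most $n^{-3}E_0$. Thus $\bar E\le3E_0$. For $\iota=1$, the
mean grows by $m\theta(\ell-1)^2\ge18\eps E_0$. The star contributes at
most $\eps E_0/10$ to the standard deviation, and the remaining pairs
contribute at most $E_0/(s\sqrt\ell)+n^{-3}E_0=o(\eps E_0)$. Rounding
changes the value by at most $N\ell^2=o(\eps E_0)$. With probability
$0.999$, the value is therefore within $\eps E_0$ of its mean. Finally,
$(1+\eps)(\bar E+\eps E_0)<(1-\eps)(\bar E+17\eps E_0)$ for
$\eps\le1/2$.
\end{proof}

\subsection{Moving the star along the path}

The anchor, the reserves, and the telescoping sum in the next proof
follow the ideas of~\cite{CCY26}, where a single column is moved. The new
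ingredient is the operator inequality~\eqref{eq:joint}, which lets any
group of columns cross a link together.

\begin{lemma}\label{lem:represent}
Fix vectors $a_e$, one for each pair, that span a space of dimension at
most $nd$. With probability at least $0.99$ over the layout, there are a
set $I\subseteq[m]$ with $|I|\ge(1-10^{-6})m$ and coefficients $c_f$,
supported on link and inner pairs, such that
\[
 \sum_{i\in I}a_{x_iy}=\sum_fc_fa_f,\qquad
 \sum_{f\text{ link}}c_f^2\le4g\ell m,\qquad
 \sum_{f\text{ inner}}c_f^2\le n^4.
\]
\end{lemma}
\begin{proof}
By the norm of a linear combination, we mean the Euclidean norm of its
coefficients.

\emph{Step 1: small leverage.}
For $Q\subseteq V\setminus C$ and a pair $f\subseteq Q$, let $\lev_Q(f)$
be the leverage score of $a_f$ among the vectors of all pairs inside $C$
or inside $Q$. If $C$ is random, $Q$ is a random $q$-subset of its
complement, and $f$ is a random pair in $Q$, then
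\begin{equation}\label{eq:avg-lev}
 \E\lev_Q(f)\le4d/(q-1).
\end{equation}
To see this, choose $\lfloor|C|/q\rfloor$ random disjoint $q$-subsets of
$C$. Together with $Q$, they form at least $n/(2q)$ exchangeable sets.
Keep only the pairs inside these sets, which can only increase leverage
scores. The scores then sum to at most $nd$, and~\eqref{eq:avg-lev}
follows by symmetry.

\emph{Step 2: one reserve.}
Given $C$ and $y$, let $V'=V\setminus(C\cup\{y\})$ and $n'=|V'|$. Call a
$t$-set $T\subseteq V'$ \emph{thin} if
$\sum_{u\in T}\lev_{T\cup\{y\}}(uy)\le d/\kappa$. Say that $T$
\emph{serves} $v\in V'$ if $T$ is thin, $v\notin T$, and
$\lev_{T\cup\{v,y\}}(vy)\le1/2$.

Suppose that $T$ serves $v$. By Lemma~\ref{lem:block}, $a_{vy}$ is a
combination of norm at most one of the pairs inside $C$, the pairs inside
$T$, and the pairs joining $v$ or $y$ to $T$. Write the part that joins
$y$ to $T$ as $A_1\gamma$, where $A_1$ has the columns $a_{uy}$ for
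$u\in T$. Apply Lemma~\ref{lem:block} again, to $A_1$ and the pairs
inside $C$ or $T$. It gives a subspace $\mathcal E_T$ of dimension at
most $2d/\kappa$ that does not depend on $v$. Let $\rho_T(v)$ be the
image under $A_1$ of the projection of $\gamma$ onto $\mathcal E_T$. Then
\begin{equation}\label{eq:serve}
 a_{vy}=\rho_T(v)
 +\underbrace{(\text{pairs inside $C$ or $T$})}_{\text{norm}\le2}
 +\underbrace{(\text{pairs from $v$ to $T$})}_{\text{norm}\le1}.
\end{equation}
The vector $\rho_T(v)$ lies in $A_1\mathcal E_T$ and is a combination of
norm at most one of pairs from $y$ to $T$.

\emph{Step 3: two reserves.}
For $t$-sets $T,T'\subseteq V'$, put $z_v=\rho_T(v)-\rho_{T'}(v)$ if both
sets serve $v$, and $z_v=0$ otherwise. These vectors span a space of
dimension at most $4d/\kappa$. Take weights $\pi_v$ from
Fact~\ref{fact:reweight} with $u=4d/(\kappa^2n')$, using the same weights
for $(T,T')$ and $(T',T)$. At most $\kappa n'$ of them differ from one.
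Say that $v$ \emph{passes} between $T$ and $T'$ if both sets serve $v$
and $\pi_v=1$.

Let $C$ and $y$ be random, and choose $v$, $T$, and $T'$ independently
and uniformly in $V'$. By~\eqref{eq:avg-lev} and Markov's inequality, $v$
fails to pass with probability at most
\[
 2\Bigl(\frac t{n'}+4\kappa+\frac{8d}{t+1}\Bigr)+\kappa\le26\kappa.
\]
Given $C$ and $y$, call $v$ \emph{typical} if it passes with probability
at least $0.99$ over $T$ and $T'$. Each terminal is atypical with
probability at most $2600\kappa$. Let $I$ index the typical terminals.
Then $|I|\ge(1-10^{-6})m$ except with probability $0.0026$.

\emph{Step 4: routes and helpers.}
Fix $C$ and $y$. Each bad event in this step involves only the terminals
and at most three blocks, hence $O(s)=o(\sqrt{n'})$ vertices. We bound its
probability when all terminals, helper vertices, and reserves are drawn
independently and uniformly from $V'$. The true law is obtained by
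conditioning on disjointness, which at most doubles the probability.

For a typical terminal $x_i$, call $T$ \emph{popular} if $x_i$ passes
between $T$ and a random $T'$ with probability at least $0.9$. A random
$T$ is popular with probability at least $0.9$. Thus a block with odd
index $j$ contains a popular reserve except with probability $0.1^g$, and
we let $T_j^i$ be the first one. For even $j$, each reserve of $B_j$ lets
$x_i$ pass to both $T_{j-1}^i$ and $T_{j+1}^i$ with probability at least
$0.8$. Some reserve $T_j^i$ does so except with probability $0.2^g$.
Since $m\ell\le n$, with probability $1-o(1)$ every $i\in I$ has a
\emph{route} $T_1^i,\ldots,T_\ell^i$ along which $x_i$ passes at each
step.

Next, fix reserves $T\subseteq B_j$ and $T'\subseteq B_{j+1}$, and put
$\Sigma=\sum_{v\in V'}\pi_vz_vz_v^\top$. For a uniform $v$, the matrix
$\pi_vz_vz_v^\top$ has mean $\Sigma/n'$ and is at most $u\Sigma$. Also
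$h/(n'u)\ge100\ln n$. By the matrix Chernoff bound~\cite{Tro12}, a sum of
$h$ independent copies lies between $h\Sigma/(2n')$ and $2h\Sigma/n'$,
except with probability $n^{-10}$. Apply the lower bound to the helpers,
and apply the upper bound to the $m\le h$ terminals, padded with extra
samples. With probability $1-o(1)$, for all $j$, $T$, and $T'$,
\begin{equation}\label{eq:joint}
 \sum_{i=1}^m\pi_{x_i}z_{x_i}z_{x_i}^\top
 \preceq4\sum_{v\in H_j}z_vz_v^\top.
\end{equation}

\emph{Step 5: telescoping.}
For $i\in I$, abbreviate $\rho_j^i=\rho_{T_j^i}(x_i)$ and write
\[
 a_{x_iy}=(a_{x_iy}-\rho_1^i)+\sum_{j<\ell}(\rho_j^i-\rho_{j+1}^i)+\rho_\ell^i.
\]
Since $x_i\in B_1^+$ and $y\in B_\ell^+$, the first and last terms are
combinations of inner pairs, of total norm at most four.

Sum over $i\in I$, and group the middle terms by the triple $(j,T,T')$.
Let $G$ be the set of indices $i$ whose route uses $T\subseteq B_j$ and
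$T'\subseteq B_{j+1}$. These indices have $\pi_{x_i}=1$. An inequality
$XX^\top\preceq4YY^\top$ implies $X=YK$ with $\norm K\le2$.
Hence~\eqref{eq:joint} gives
\[
 \sum_{i\in G}z_{x_i}=\sum_{v\in H_j}\gamma_vz_v,\qquad
 \norm\gamma^2\le4|G|.
\]
Let $v\in H_j$ have $z_v\ne0$. Subtracting~\eqref{eq:serve} for $T$ and
for $T'$ cancels $a_{vy}$. This writes $z_v$ as a combination of inner
pairs, of norm at most five, plus a combination of link pairs from $v$ to
$T'$, of norm at most one. Different helpers use different link pairs.
The group therefore has link coefficients of squared norm at most $4|G|$,
supported between $H_j$ and $T'$.

A link pair is used by at most $g$ groups, and the group sizes sum to at
most $\ell m$. By Cauchy--Schwarz, the link coefficients have total
squared norm at most $4g\ell m$. The inner coefficients of a group have
norm at most $5\norm\gamma_1\le10\sqrt h\,|G|$, so their total norm is at
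most $4m+10\sqrt h\,\ell m\le n^2$.
\end{proof}

\subsection{From memory states to a subspace}

Let $R=n^{110}$, and let $X_1,\ldots,X_R$ be independent and uniform on
$\{1,3\}^N$, with sum $X$. Feed these vectors, coordinate by coordinate,
to a deterministic algorithm with $\mathsf S$ bits of memory. Let
$\mathsf q_i$ be its state after $X_i$, and put
$\mathsf q=(\mathsf q_1,\ldots,\mathsf q_R)$.

\begin{lemma}\label{lem:subspace}
With probability at least $0.99$ over $\mathsf q$, there is an orthogonal
projection $P$ of rank $O(\mathsf S+1)$ with the following property. Let
$X$ have its conditional law given $\mathsf q$, and let $\zeta$ be
independent of $X$, with independent Gaussian coordinates of standard
deviations $\sigma_e\ge n^{38}$. Then for all $c,v\in\R^N$ with $Pv=0$,
\[
 \TV(\zeta-X+c+v,\ \zeta-X)
 \le\frac12\Bigl(\sum_e\frac{c_e^2}{\sigma_e^2}\Bigr)^{1/2}
   +\frac{4\norm v}{\sqrt R}+O(1/n).
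\]
\end{lemma}
\begin{proof}
Given $\mathsf q$, the vectors $X_i$ are independent, and $X_i$ is
uniform on the set $A_i$ of vectors that take $\mathsf q_{i-1}$ to
$\mathsf q_i$. The quantity $e_i=\log_2(2^N/|A_i|)$ has expectation
$H(\mathsf q_i\mid\mathsf q_{i-1})\le\mathsf S$. With probability at
least $0.99$, the average of the $e_i$ is at most $100\mathsf S$. Fix
such a $\mathsf q$. Let $m_i$ and $\Sigma_i$ be the conditional mean and
covariance of $X_i$. Let $P$ project onto the eigenvectors of
$\Sigma=\sum_i\Sigma_i$ with eigenvalue below $R/64$, and let $k$ be its
rank.

\emph{The rank is small.} Suppose $k\ge1$. We have
$\sum_i\E\norm{P(X_i-m_i)}^2=\tr(P\Sigma)\le kR/64$. Thus at least $3R/4$
indices satisfy $\E\norm{P(X_i-m_i)}^2\le k/16$, and at least $R/2$
satisfy $e_i\le200\mathsf S$. For an index with both properties, at least
half of $A_i$ satisfies $\norm{P(X_i-m_i)}^2\le k/8$.
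Fact~\ref{fact:smallball} gives $2^{-200\mathsf S-1}\le2e^{-ck}$, so
$k=O(\mathsf S+1)$.

\emph{Replacing $X$ by a Gaussian.} Let $Y$ be the sum of independent
vectors $Y_i\sim N(m_i,\Sigma_i)$. For any measurable $f$ with values in
$[0,1]$, the function $x\mapsto\E f(\zeta-x)$ is smooth. Differentiating
the Gaussian density shows that its third derivatives along unit vectors
are $O(n^{-114})$. Replace $X_i$ by $Y_i$ one index at a time, and expand
around $m_i$. The terms of order at most two agree, and both
$\E\norm{X_i-m_i}^3$ and $\E\norm{Y_i-m_i}^3$ are $O(N^{3/2})=O(n^3)$.
Therefore
\[
 \TV(\zeta-X,\zeta-Y)=O(Rn^3n^{-114})=O(1/n).
\]

\emph{Shifting the Gaussians.} Shifting a Gaussian with covariance
$\Sigma'$ by a vector $x$ in the range of $\Sigma'$ changes its law by at
most $\frac12(x^\top\Sigma'^+x)^{1/2}$ in total variation. Absorb $c$
into $\zeta$ and $v$ into $Y$. Since $Pv=0$, the vector $v$ lies in the
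range of $\Sigma$ and satisfies $v^\top\Sigma^+v\le64\norm v^2/R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Draw the layout, $\iota$, and $w$ independently of $X_1,\ldots,X_R$. The
stream presents $X_1,\ldots,X_R$ and then $w-X$, and the query is $\phi$.
When $0\le w\le n^{50}$, this is a valid stream with $M,U\le n^{113}$ in
which no weight is ever negative. By Lemma~\ref{lem:gap}, an algorithm as
in the theorem determines $\iota$ with probability at least $0.74$. Fix
its random string so that this remains true.

Suppose that $\mathsf S\le c_0nd$ for a small absolute constant $c_0$.
With probability at least $0.99$, Lemma~\ref{lem:subspace} gives a
projection $P$ of rank at most $nd$. This projection depends only on
$\mathsf q$, so it is independent of the layout. Apply
Lemma~\ref{lem:represent} to the columns $a_e$ of $P$. Multiply its
coefficients by $\theta$, and add the coefficient $\theta$ on each star
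pair $x_iy$ with $i\notin I$. The resulting vector $c$ satisfies
$Pc=P(\theta\ind_F)$, and
\[
 \sum_e\frac{c_e^2}{\sigma_e^2}
 \le\underbrace{10^{-6}m\cdot\frac{100\,\theta^2}{w_0^2\eps^2m}}_{\text{star}}
  +\underbrace{4g\ell m\cdot\frac{100\,\theta^2\ln n}{w_1^2}}_{\text{link}}
  +\underbrace{n^4\cdot\frac{100\,\theta^2\ln n}{n^{10}w_0^2}}_{\text{inner}}.
\]
The first term equals $0.04$, and the third is $o(1)$. Using
$m\ge1/(\eps^2\ln n)$, $\ell\ge n/(5s)$, and $s=O(d\log n)$, the second
term is
\[
 O\Bigl(\frac{\eps^2s^4\log^2n}{m\ell}\Bigr)
 =O\Bigl(\frac{\eps^4d^5\log^8n}{n}\Bigr)=O(1/\log^2n).
\]
The sum is therefore at most $1/16$. The vector $v=\theta\ind_F-c$ has
$Pv=0$ and $\norm v\le n^{50}$. By Lemma~\ref{lem:subspace}, the
conditional laws of $\mu+\iota\theta\ind_F+\zeta-X$ for $\iota=0$ and
$\iota=1$ are at total variation distance at most $1/8+o(1)$.

Since $X$ is integral, the last part of the stream is
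$w-X=\lfloor\mu+\iota\theta\ind_F+\zeta-X\rfloor$. The answer of the
algorithm is a function of this vector, $\mathsf q$, and the layout.
Including the failure probabilities of the two lemmas, the algorithm
determines $\iota$ with probability at most
$\frac12+\frac12(0.02+\frac18+o(1))<0.6$. This is a contradiction. Hence
$\mathsf S>c_0nd=\Omega(n^{6/5}\eps^{-4/5}/\log^2n)$, which proves
Theorem~\ref{thm:lower}.

\end{document}
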